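\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{sumtheorem}{Theorem}
\renewcommand{\thesumtheorem}{\Alph{sumtheorem}}
\newtheorem{sumcorollary}{Corollary}[sumtheorem]
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\nH}{\mathbb{H}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Imag}{Im}

\title{A traveling salesman theorem for the Loewner energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
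\begin{abstract}
We ask how much Loewner energy a curve needs in order to pass through a given closed set $E$, and we answer the question for every $E$, up to absolute constants. The minimal energy is comparable to the sum of three geometric costs: the squares of Jones's $\beta$-numbers, a twisting cost across the annuli that miss $E$, and the cost of a cheapest network connecting $E$. None of the three can be omitted. As consequences, we characterize the closed subsets of Weil--Petersson curves, and we show that the Loewner energy of a curve is comparable to its $\beta^2$-sum with constants that do not depend on the curve.
\end{abstract}
\subjclass[2020]{30C35, 30C75, 28A75}
\maketitle

\section{Introduction and main results}

\subsection{Loewner energy and a minimization question}
Loewner's equation encodes a simple curve $\gamma$ growing from $0$ in the upper half plane $\nH$ by a real driving function $\lambda$, and the \emph{Loewner energy} of $\gamma$ is $I(\gamma)=\frac12\int\dot\lambda^2\,dt$. Rohde and Wang \cite{RW} extended $I$ to Jordan curves on the sphere. There it is M\"obius invariant, vanishes only on circles, and is finite exactly for the Weil--Petersson quasicircles \cite{WangEquiv}.

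The least energy with which $\gamma$ can reach the point $e^{i\theta}$ is
\begin{equation}\label{Eq:OnePoint}
-8\log\sin\theta .
\end{equation}
Wang \cite{WangReverse} found this formula using SLE, and Mesikepp \cite{Mes} derived it deterministically and computed the driver of the minimizer. We study the general question of which \eqref{Eq:OnePoint} is the first case.
\begin{quote}
\emph{What is the infimal energy among all curves that contain a given closed set, and for which sets is it finite?}
\end{quote}

For a finite set, minimizers exist \cite{RW}, are piecewise geodesic \cite{MRW}, and are unique in each isotopy class \cite{BJRW}. For a smooth arc, the minimizer adds a hyperbolic geodesic \cite{MW}. These results describe the optimal curve, but they do not estimate its energy from the geometry of the set. When the set is a whole Jordan curve, Bishop \cite{Bishop} proved that the energy is finite if and only if the squares of its $\beta$-numbers are summable. Recently Martino and Wang \cite{MW} compared the Loewner and M\"obius energies of a curve, with a constant that in one direction depends on the quasicircle constant.

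For length in place of energy, the question is answered by Jones's traveling salesman theorem \cite{Jones}. It is natural to ask whether Bishop's sum likewise detects the \emph{subsets} of Weil--Petersson curves. (To our recollection this is among the questions that close \cite{Bishop}.) We will see that it does not, and we find what is missing.

\subsection{Answering the question: three costs}\label{Intro:Costs}
By M\"obius invariance we may place one of the prescribed points at $\infty$. From now on a \emph{curve} is a Jordan curve through $\infty$, and $E\subset\C$ is a closed set with at least two points. Put
\[
m(E):=\inf\{I(\Gamma):\Gamma\text{ is a curve containing }E\},\qquad d(z):=\dist(z,E).
\]
We measure flatness in the closed disk $B(z,r)$ with lines $L$ through its center,
\[
\beta_E(z,r):=\frac1r\,\inf_{L\ni z}\ \sup_{y\in E\cap B(z,r)}\dist(y,L).
\]
Fix nested nets $N_k\subset N_{k+1}\subset E$, $k\in\mathbb Z$, such that $N_k$ is $2^{-k}$-separated and comes within $2^{1-k}$ of every point of $E$. A \emph{node} is a pair $p=(x,k)$ with $x\in N_k$. Its center is $x_p=x$ and its scale is $r_p=2^{-k}$.

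The \emph{bending cost} is the $\beta^2$-sum
\[
\cB(E):=\sum_p\beta_E(x_p,4r_p)^2 .
\]

Call $p$ \emph{thick} if some $y\in E$ has $r_p\le|y-x_p|\le4r_p$. Choose such a $y$, and let $L_p$ be the line through $x_p$ and $y$. The \emph{twisting cost} is
\[
\cT(E):=\sum_x\ \sum_{k<k'}\frac{\angle(L_{x,k},L_{x,k'})^2}{k'-k}.
\]
Here $x$ runs over the net points, $k<k'$ runs over the pairs of consecutive levels at which $(x,\cdot)$ is thick, and $\angle\in[0,\pi/2]$ is the angle between two lines. So turning by $\vartheta$ across an empty annulus costs about $\vartheta^2$ divided by its modulus.

Finally, the \emph{Steiner cost} is
\[
\cS(E):=\inf_K\ \sum_Q\ \sup_{z\in K\cap Q}\beta_E\big(z,4d(z)\big)^2 ,
\]
where $K$ runs over the connected subsets of $\hat\C$ containing $E\cup\{\infty\}$, and $Q$ over the Whitney squares of $\C\setminus E$ that meet $K$. The network $K$ may branch freely. It pays nothing where it lines up with the nearby part of $E$, and at most one unit per Whitney square elsewhere.

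\begin{sumtheorem}\label{Thm:Main}
There are absolute constants $c,C>0$ such that, for every closed set $E$ and all choices of nets and lines,
\[
c\,\big(\cB(E)+\cT(E)+\cS(E)\big)\ \le\ m(E)\ \le\ C\,\big(\cB(E)+\cT(E)+\cS(E)\big).
\]
Infinite values are allowed. If $\cB(E)+\cT(E)\le c$, the term $\cS(E)$ may be omitted.
\end{sumtheorem}

The theorem covers the chordal problem as well, since a chord $\gamma$ from $0$ to $\infty$ in $\nH$ has the same energy as the curve $[0,\infty)\cup\{z^2:z\in\gamma\}$ \cite{RW}. In this way it explains both regimes of \eqref{Eq:OnePoint}. The quadratic behavior at $\theta=\pi/2$ is already present in $\cB+\cT$, while the logarithmic blow-up at $\theta=0$ is entirely Steiner cost (Example \ref{Eg:OnePoint}).

\subsubsection{Two corollaries of Theorem \ref{Thm:Main}}
For connected sets only the bending cost survives, and we obtain a quantitative form of Bishop's theorem.

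\begin{sumcorollary}\label{Cor:Connected}
If $E\cup\{\infty\}$ is connected, then $c\,\cB(E)\le m(E)\le C\,\cB(E)$. In particular, every curve $\Gamma$ satisfies
\[
c\,\cB(\Gamma)\le I(\Gamma)\le C\,\cB(\Gamma)
\]
with absolute constants.
\end{sumcorollary}

If we only ask whether $m(E)$ is finite, the Steiner cost reduces to a topological condition.

\begin{sumcorollary}\label{Cor:Subsets}
The set $E\cup\{\infty\}$ lies on a Weil--Petersson curve if and only if
\begin{enumerate}[$(i)$]
\item $\cB(E)+\cT(E)<\infty$, and
\item either $\C\setminus E$ is connected or $E\cup\{\infty\}$ is a Jordan curve.
\end{enumerate}
\end{sumcorollary}

The twisting cost cannot be dropped here, even when $E$ is a convergent sequence (Example \ref{Eg:Twist}).

\subsection{Methods}
The proof is deterministic, and it treats a curve as the zero set of a function with second derivatives in $L^2$. For the lower bound this function is the signed reciprocal of the hyperbolic density on the two sides of the curve. For the upper bound we glue together signed distances to the lines $L_p$. Where $E$ is flat, the zero set of the result consists of smooth strands along $E$. We then join the strands into one curve with an Euler tour. The main difficulty is to pay for this only at the places where $E$ is not flat, and not at the many scales in between.

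Several of the ingredients have precedents. Gluing affine functions is Whitney's method. Coherent families of lines appear in the work of David and Toro \cite{DT} on flat sets with holes, and nearly empty annuli also need separate care in Sobolev extension problems \cite{FIL}. Lemma \ref{Lemma:Defining} is an estimate of the type introduced by Dorronsoro \cite{Dor}. The link between $\beta$-numbers and derivatives of Riemann maps goes back to Bishop and Jones \cite{BJ}. Bounding the energy by extending the tangent angle is the point of view of Viklund and Wang \cite{VW}.

\subsection{Outline of the paper}
We collect background in \S\ref{Sec:Background}. In \S\ref{Sec:Curve} we compare $I$ with $\cB$ for a single curve and deduce the lower bound of Theorem \ref{Thm:Main}. We prove the upper bound for flat sets in \S\ref{Sec:Height} and in general in \S\ref{Sec:General}. The corollaries and examples are in \S\ref{Sec:Cor}.

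\section{Background and notation}\label{Sec:Background}

Constants $c,C$ are absolute unless we say otherwise, and $a\asymp b$ means $ca\le b\le Ca$. A curve is \emph{smooth} if its part in $\C$ is an embedded $C^\infty$ line.

\subsection{The Loewner energy}
Let $h$ map the two sides of a curve $\Gamma$ conformally onto the upper and lower half planes, fixing $\infty$. Wang's formula \cite{WangEquiv}, which we take as the definition (as in \cite{MW}), is
\begin{equation}\label{Eq:Energy}
I(\Gamma)=\frac1\pi\int_{\C\setminus\Gamma}\Big|\frac{h''}{h'}\Big|^2=\frac1\pi\int_{\C\setminus\Gamma}|\nabla\arg h'|^2 .
\end{equation}
We use the following facts.
\begin{enumerate}[$(i)$]
\item If $I(\Gamma)<\infty$, the analytic curves $h^{-1}(\R+iy)$, $y>0$, have energy at most $I(\Gamma)$ \cite[Cor.~1.5]{VW}.
\item Curves of bounded energy are uniform quasicircles \cite[Prop.~2.9]{RW}, and \eqref{Eq:Energy} is lower semicontinuous by Fatou's lemma. Consequently, if each point of $E$ is a limit of points of curves $\Gamma_n$, then
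\begin{equation}\label{Ineq:LSC}
m(E)\le\liminf_{n\to\infty}I(\Gamma_n).
\end{equation}
\item If $f:\mathbb D\to\Omega\subset\C$ is conformal, $w=f(0)$, and $P\subset\Omega$ is a path, Beurling's estimate \cite[Ch.~III]{GM} gives
\begin{equation}\label{Ineq:Beurling}
\diam f^{-1}(P)\le C\big(\dist(w,\partial\Omega)/\dist(w,P)\big)^{1/2}.
\end{equation}
\end{enumerate}

\subsection{Whitney squares and $\beta$-numbers}
Let $X\subset\C$ be closed. The Whitney squares $Q$ of $\C\setminus X$ are dyadic, and their diameters $|Q|$ satisfy $|Q|\le\dist(Q,X)\le4|Q|$. We write $x_Q$ for a point of $X$ nearest to $Q$. Every nonnegative $1$-Lipschitz function $f$ has a \emph{regularization} $\tilde f\asymp f$, smooth on $\{f>0\}$, with $|D^j\tilde f|\le Cf^{1-j}$ for $j\le2$; the construction is that of \cite[Ch.~VI]{Stein}.

If $y,y'\in X\cap B(x,s)$ are at distance at least $s/a$ from $x$, comparing with the optimal line gives
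\begin{equation}\label{Ineq:Angle}
\angle(y-x,y'-x)\le\pi a\,\beta_X(x,s).
\end{equation}

\begin{lemma}[``Sampling'']\label{Lemma:Sampling}
Let $z_i\in X$ and $s_i>0$. Suppose that every disk, of any radius $s$, contains at most $n$ of the $z_i$ with $s\le s_i\le2s$. Then $\sum_i\beta_X(z_i,s_i)^2\le Cn\,\cB(X)$.
\end{lemma}
\begin{proof}
Choose a node $p$ of $X$ with $s_i\le r_p<2s_i$ and $|z_i-x_p|\le2r_p$. Translating its optimal line through $z_i$ gives $\beta_X(z_i,s_i)\le16\beta_X(x_p,4r_p)$. Each node is chosen at most $Cn$ times.
\end{proof}

\section{The energy of a single curve}\label{Sec:Curve}

In this section $\delta(z):=\dist(z,\Gamma)$. We begin with a lemma that serves both directions of Theorem \ref{Thm:Main}.

\begin{lemma}\label{Lemma:Defining}
Let $\Gamma$ be a smooth curve, and let $u\in W^{2,2}_{\rm loc}(\C)$ vanish on $\Gamma$ and satisfy $|u|\ge c_0\delta$. Then $\cB(\Gamma)\le C(c_0)\int_\C|D^2u|^2$.
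\end{lemma}
\begin{proof}
Constants in this proof may depend on $c_0$. For a node $p$ of $\Gamma$ put $B_p=B(x_p,4r_p)$, $\beta_p=\beta_\Gamma(x_p,4r_p)$ and
\[
\omega_p=r_p\Big(r_p^{-2}\int_{B_p}|D^2u|^{3/2}\Big)^{2/3}.
\]
Call $p$ \emph{porous} if some $z_p\in B_p$ has $\delta(z_p)\ge r_p/100$.

By the Sobolev--Poincar\'e inequality there is an affine $\ell$ with $|u-\ell|\le C\omega_pr_p$ on $B_p$. If $p$ is porous and $\omega_p$ is small, comparing the values at $x_p$ and $z_p$ shows $|\nabla\ell|\ge c$. Then $\Gamma\cap B_p$ lies within $C\omega_pr_p$ of the line $\{\ell=\ell(x_p)\}$. Since $\beta_p\le1$, we get $\beta_p\le C\omega_p$ for every porous node. The disks $B(z_p,r_p/200)$ have bounded overlap, because $\delta\asymp r_p$ on them. On such a disk the Hardy--Littlewood maximal function $g$ of $|D^2u|^{3/2}$ is at least $c(\omega_p/r_p)^{3/2}$. Hence
\begin{equation}\label{Ineq:Porous}
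\sum_{p\text{ porous}}\beta_p^2\le C\int g^{4/3}\le C\int|D^2u|^2 .
\end{equation}

It remains to count the nodes $p$ that are not porous. Let $z\in B(x_p,r_p)\setminus\Gamma$. The statement ``$\delta<s/100$ on $B(z,s)$'' is true for $s=r_p$ and false for small $s$. Pick a dyadic $s<r_p$ for which it is false, but true for $2s$. Let $q$ be a node of scale $s$ nearest to $z$. Then $B_q\supset B(z,1.02s)$, so $q$ is porous. Also $\beta_q\ge1/5$, since $\Gamma$ comes within $s/50$ of every point of $B(z,s)$.

As $\Gamma$ has zero area, the disks $B_q$ obtained in this way cover almost all of $B(x_p,r_p)$. Thus $1\le C\sum_q(r_q/r_p)^2$, summed over the porous $q$ with $\beta_q\ge1/5$, $r_q\le r_p$ and $|x_q-x_p|\le4r_p$. Each $q$ occurs for boundedly many $p$ of each scale. Summing over $p$, the number of non-porous nodes is at most $C$ times the left side of \eqref{Ineq:Porous}.
\end{proof}

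\begin{proposition}\label{Prop:Lower}
Every curve satisfies $\cB(\Gamma)\le C\,I(\Gamma)$.
\end{proposition}
\begin{proof}
Suppose first that $\Gamma$ is smooth, and put $u=\Imag h/|h'|$. By Koebe's theorems $|u|\asymp\delta$, and $N:=h''/h'$ satisfies $|N|\le C/\delta$. Off $\Gamma$,
\[
\nabla u=\nu-u\nabla\log|h'|,\qquad \nu:=\nabla\Imag h/|h'| ,
\]
where $\nu$ is a unit vector with $|\nabla\nu|=|N|$. On $\Gamma$ the two limits of $\nu$ are the same unit normal. So $u$ is $C^1$ and piecewise smooth, and $u\in W^{2,2}_{\rm loc}$. Differentiating again gives $|D^2u|\le C(|N|+\delta|N'|)$. Cauchy's estimate on Whitney squares gives $\int\delta^2|N'|^2\le C\int|N|^2$. Thus $\int|D^2u|^2\le C\,I(\Gamma)$, and Lemma \ref{Lemma:Defining} applies.

For general $\Gamma$ of finite energy put $\Gamma^y=h^{-1}(\R+iy)$. Given finitely many nodes $p$ of $\Gamma$, choose points $z_p^y\in\Gamma^y$ tending to $x_p$ as $y\to0$. Then $\beta_\Gamma(x_p,4r_p)\le\frac54\liminf\beta_{\Gamma^y}(z_p^y,5r_p)$. The claim follows from Lemma \ref{Lemma:Sampling}, the smooth case, and $I(\Gamma^y)\le I(\Gamma)$.
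\end{proof}

\begin{proposition}\label{Prop:Upper}
Every smooth curve satisfies $I(\Gamma)\le C\,\cB(\Gamma)$.
\end{proposition}
\begin{proof}
For a Whitney square $Q$ of $\C\setminus\Gamma$, let $b_Q=\beta_\Gamma(x_Q,100|Q|)$, with optimal line $L_Q$. Let $Q^*$ be the concentric dilate of $Q$ by $9/8$. By Lemma \ref{Lemma:Sampling}, $\sum b_Q^2\le C\cB(\Gamma)$. Call $Q$ \emph{rough} if $b_Q>10^{-4}$. There are at most $C\cB(\Gamma)$ rough squares.

\emph{Step 1: climbing.} Let $z\in Q$ with $Q$ not rough, so that $\Gamma\cap B(x_Q,100|Q|)$ lies within $|Q|/100$ of $L_Q$. Move $z$ a distance $20|Q|\le20\delta(z)$ perpendicularly away from $L_Q$. The segment misses $\Gamma$, and its endpoint $z'$ has $3\delta(z)\le\delta(z')\le21\delta(z)$. We can repeat this until we land in a rough square. If $z''$ is any of the points reached, the path from $z$ to $z''$ has length at most $10\delta(z'')$.

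\emph{Step 2: clean squares.} Call $Q$ \emph{$n$-clean} if
\[
\beta_\Gamma(x_Q,n|Q|)\le n^{-2}\qquad\text{and}\qquad\sum\big\{|R|:R\text{ rough},\ R\subset B(x_Q,n|Q|)\big\}\le|Q| .
\]
At most $C(n)\cB(\Gamma)$ squares are not $n$-clean. For the first condition this follows from Lemma \ref{Lemma:Sampling}. For the second, note that for each rough $R$ the sum of $|R|/|Q|$ over all $Q$ with $R\subset B(x_Q,n|Q|)$ is at most $C(n)$.

We claim there is an absolute $n$ with the following property. If $Q$ is $n$-clean and $w\in Q^*$, then the level line of $\Imag h$ through $w$ makes an angle less than $1/10$ with $L_Q$.

If not, take a counterexample $(\Gamma_n,Q_n,w_n)$ for each $n$. Normalize so that $x_{Q_n}=0$, $|Q_n|=1$, and $\Gamma_n\cap B(0,n)$ lies in the strip $|\Imag z|\le1/n$. Then $L_{Q_n}\to\R$. Let $B_n^\pm$ be the parts of $B(0,n)$ above and below the strip. By the second condition, for large $n$ some circle $S_n$ about $0$ with radius in $[n/8,n/4]$ has $\dist(S_n,R)>50|R|$ for every rough $R\subset B(0,n)$. So any point of $S_n\setminus\Gamma_n$ can climb until $\delta\ge1$ without landing in a rough square. It is therefore joined to $B_n^+\cup B_n^-$ by a path of bounded length that misses $\Gamma_n$.

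Both sides of $\Gamma_n$ meet $S_n$, so $B_n^+$ and $B_n^-$ lie on different sides. We may assume that the side $\Omega_n$ containing $w_n$ contains $B_n^+$. Along a subsequence $w_n\to w\in\nH$, and $\Omega_n\to\nH$ in the Carath\'eodory sense. The Riemann maps $f_n:\mathbb D\to\Omega_n$ with $f_n(0)=w_n$ and $f_n'(0)>0$ thus converge to a M\"obius map $f:\mathbb D\to\nH$.

The hyperbolic ray from $w_n$ to $\infty$ in $\Omega_n$ meets $S_n$ at some point $z_n$. For fixed large $T$ we can join $z_n$ to $iT$ in $\Omega_n\cap\{|z|\ge T\}$, by first climbing and then moving inside $B_n^+$. By \eqref{Ineq:Beurling}, $|f_n^{-1}(z_n)-f_n^{-1}(iT)|\le CT^{-1/2}$. Letting $n\to\infty$ and then $T\to\infty$ gives $f_n^{-1}(z_n)\to f^{-1}(\infty)$. So the initial direction of the ray tends to the vertical. The ray is orthogonal to the level lines of $\Imag h$, and we have a contradiction. Fix this $n$.

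\emph{Step 3: a competitor.} The harmonic function $\varphi=-\arg h'$ is the direction of the level lines modulo $\pi$, and $|\nabla\varphi|\le C/\delta$. For clean $Q$, let $\alpha_Q$ be the argument of $L_Q$ for which $|\varphi-\alpha_Q|<1/10$ on $Q^*$. Take a Whitney partition of unity $\theta_Q$ supported in the $Q^*$, and set
\[
b=\sum_{Q\text{ clean}}\theta_Q(\varphi-\alpha_Q),\qquad\psi=\varphi-b .
\]
If $Q$ and $Q'$ are clean neighbors, then $|\alpha_Q-\alpha_{Q'}|=\angle(L_Q,L_{Q'})\le C(b_Q+b_{Q'})$, because both lines approximate a common subarc of $\Gamma$ of diameter $\asymp|Q|$. So if $Q$ and all its neighbors $Q'$ are clean, then $|\nabla\psi|\le C\max_{Q'}(b_Q+b_{Q'})/|Q|$ on $Q$. On any other square $|\nabla\psi|\le C/|Q|$. Hence $\int|\nabla\psi|^2\le C\cB(\Gamma)$.

The function $b$ is bounded, and it tends to $0$ at each finite point of $\Gamma$ because $\Gamma$ is smooth. Let $\zeta\in C_c^\infty(\C)$ with $0\le\zeta\le1$, and test $\Delta\varphi=0$ against $\zeta^2(|b|-\eta)_+\operatorname{sgn}b$. The Cauchy--Schwarz inequality and $\eta\to0$ give
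\[
\int\zeta^2|\nabla b|^2\le C\int|\nabla\psi|^2+C\int|\nabla\zeta|^2 .
\]
Now let $\zeta\to1$ with $\int|\nabla\zeta|^2\to0$. We obtain $\pi I(\Gamma)=\int|\nabla(\psi+b)|^2\le C\cB(\Gamma)$.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem \ref{Thm:Main}]
Let $\Gamma\supset E$ be a curve. By Proposition \ref{Prop:Lower} it suffices to bound each cost by $C\cB(\Gamma)$. For $\cB(E)$, and for $\cS(E)$ with $K=\Gamma$, this follows from $\beta_E\le\beta_\Gamma$ and Lemma \ref{Lemma:Sampling}.

For $\cT(E)$, note that $\Gamma$ has a point at every distance $2^{-j}$ from a net point $x$. Applying \eqref{Ineq:Angle} at each level between two consecutive thick levels $k<k'$ gives
\[
\angle(L_{x,k},L_{x,k'})\le C\sum_{j=k}^{k'}\beta_\Gamma(x,4\cdot2^{-j}).
\]
The Cauchy--Schwarz inequality and Lemma \ref{Lemma:Sampling} complete the proof.
\end{proof}

\section{Height functions and flat sets}\label{Sec:Height}

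\subsection{A line for every node}
If $x\in N_k\setminus N_{k-1}$, then $(x,k)$ is thick, since $N_{k-1}$ has a point within $4\cdot2^{-k}$ of $x$. We give a line $L_p\ni x_p$ to the remaining nodes as follows. Between consecutive thick levels of $x$, the line turns through the smaller angle in equal steps. Beyond the first or last thick level it stays fixed. With $a_{x,j}:=\angle(L_{x,j},L_{x,j+1})$, we then have $\sum a_{x,j}^2=\cT(E)$.

Call $q$ a \emph{neighbor} of $p$ if $1/8\le r_q/r_p\le8$ and $|x_q-x_p|\le100r_p$. Put
\[
\eps_p:=\frac1{r_p}\sup_{y\in E\cap B(x_p,100r_p)}\dist(y,L_p)+\max_{q\text{ a neighbor of }p}\angle(L_p,L_q).
\]

\begin{lemma}\label{Lemma:Lines}
$\sum_p\eps_p^2\le C\big(\cB(E)+\cT(E)\big)$.
\end{lemma}
\begin{proof}
Put $b_{x,j}=\beta_E(x,1000\cdot2^{-j})$, and let $a_{x,j}=b_{x,j}=0$ if $x\notin N_j$. By Lemma \ref{Lemma:Sampling}, $\sum b_{x,j}^2\le C\cB(E)$. For $p=(x,k)$ let $e_p$ be the supremum of $\dist(y,L_p)/r_p$ over $y\in E\cap B(x,1000r_p)$.

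Given such a $y\ne x$, let $j$ be the least integer with $x\in N_j$ and $2^{-j}\le|y-x|$. Either $|y-x|<2^{1-j}$, or $j\le k$ is the first level of $x$. In both cases $(x,j)$ is thick, $j\ge k-10$ and $|y-x|\le1000\cdot2^{-j}$. By \eqref{Ineq:Angle}, $\angle(y-x,L_{x,j})\le Cb_{x,j}$. Adding the angles $a_{x,i}$ between the levels $j$ and $k$, we get
\[
e_p\le C\sum_{j\ge k-10}2^{k-j}(a_{x,j}+b_{x,j}).
\]
Young's inequality gives $\sum e_p^2\le C(\cB+\cT)$.

Now let $q$ be a neighbor of $p$. If $x_q=x_p$, then $\angle(L_p,L_q)$ is at most a sum of three terms $a_{x,i}$. Otherwise $|x_p-x_q|\ge r_p/8$, and each of the two lines makes an angle at most $C(e_p+e_q)$ with $x_q-x_p$.
\end{proof}

Call $p$ \emph{bad} if $\eps_p>\eps$. Here $\eps$ is a small absolute constant, whose choice is completed in \S\ref{Sec:General}.

\subsection{Gluing the lines}
Say that $p$ is \emph{active} at $(z,r)$ if $|z-x_p|\le10r_p$ and $r_p/2\le r\le4r_p$. Nodes active at the same point are neighbors. If $r\ge d(z)$, some node has $|z-x_p|\le4r_p$ and $r_p\le r\le2r_p$. So there is a smooth partition of unity $\theta_p(z,r)$ near $\{r\ge d(z)\}$ such that $\theta_p$ is supported where $p$ is active and its derivatives of order $j$ are $O(r^{-j})$.

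Let $\ell_p$ be a signed distance to $L_p$. At a point where no active node is bad, choose the signs of the active $\ell_p$ so that their gradients nearly agree, and put
\[
H(z,r):=\sum_p\theta_p(z,r)\ell_p(z).
\]
This is a smooth function, defined locally up to sign.

Let $\tilde d\ge d$ be a regularization of $d$. Fix a smooth $\Theta(s)\ge\max(1,s)$ that equals $1$ for $s\le1/2$ and $s$ for $s\ge2$. Given a smooth $\tau>0$ on $\C$ with $|D^j\tau|\le C\tau^{1-j}$ for $j\le2$, the \emph{height function truncated at $\tau$} is
\begin{equation}\label{Eq:Height}
u(z):=H(z,\rho(z)),\qquad\rho:=\tau\,\Theta(\tilde d/\tau).
\end{equation}
Note that $\rho\ge d$, $\rho\asymp d+\tau$ and $|D^j\rho|\le C\rho^{1-j}$. Also $\rho=\tilde d$ wherever $d\ge2\tau$.

Suppose no node active at $(z,\rho(z))$ is bad, and let $p$ be one of these nodes. Writing $u-\ell_p=\sum_q\theta_q(\ell_q-\ell_p)$, we find
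\begin{equation}\label{Ineq:Height}
|D^j(u-\ell_p)(z)|\le C\eps_p\,\rho(z)^{1-j},\qquad j=0,1,2 .
\end{equation}
For small $\eps$ this has the following consequences on the set where $u$ is defined. First, $|\nabla u|\ge1/2$ and $|u|\le C\rho$, and $|u|\le C\eps\tau$ on $E$. Second, each $p$ is active on a set of area $O(r_p^2)$, so Lemma \ref{Lemma:Lines} gives
\begin{equation}\label{Ineq:Hessian}
\int|D^2u|^2\le C\big(\cB(E)+\cT(E)\big).
\end{equation}

\begin{proposition}\label{Prop:Flat}
If no node is bad, then $m(E)\le C(\cB(E)+\cT(E))$. This applies in particular when $\cB(E)+\cT(E)$ is smaller than an absolute constant.
\end{proposition}
\begin{proof}
Take $\tau\equiv t$. Since $\C$ is simply connected, we can choose the sign of $u$ globally. The field $\nabla u/|\nabla u|^2$ is bounded, and its flow identifies $\C$ with $\Gamma_t\times\R$, where $\Gamma_t=u^{-1}(0)$. So $\Gamma_t$ is connected and is not a closed loop, which makes it a smooth curve. The flow also shows $|u|\ge\frac12\dist(\cdot,\Gamma_t)$. By Proposition \ref{Prop:Upper}, Lemma \ref{Lemma:Defining} and \eqref{Ineq:Hessian}, $I(\Gamma_t)\le C(\cB+\cT)$. Every point of $E$ is within $Ct$ of $\Gamma_t$, so we may let $t\to0$ in \eqref{Ineq:LSC}.
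\end{proof}

\section{The upper bound for general sets}\label{Sec:General}

We now assume that all three costs are finite and that some node is bad. Three absolute constants appear, chosen in this order: a small $\kappa$, a large $\Lambda$, and the small $\eps$ above.

Let $K$ be a network as in the definition of $\cS(E)$. Call a Whitney square $Q$ of $\C\setminus E$ \emph{costly} if $\beta_E(z,4d(z))>10^{-3}$ for some $z\in K\cap Q$. Fix $K$ with the fewest costly squares, so that there are at most $10^6\cS(E)$ of them. For each costly $Q$ choose a node nearest to $x_Q$ whose scale is twice the side of $Q$. This node is active at $(z,d(z))$ for all $z\in Q$.

Let $Z$ consist of these nodes and the bad nodes. By Lemma \ref{Lemma:Lines},
\begin{equation}\label{Ineq:Z}
1\le|Z|\le C(\cB+\cT+\cS).
\end{equation}
Our construction takes place at the scale
\[
\sigma(z):=\min_{p\in Z}\big(|z-x_p|+r_p\big),
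\]
which is $1$-Lipschitz and at least $d(z)$.

\subsection{Necks and zones}
The integral $\int\sigma^{-2}$ is not controlled by $|Z|$, because of long annuli that separate $Z$. We first set these aside. For nonempty $Y\subset Z$, let $x_Y$ be the center of one of its nodes, and put
\[
r_Y:=\max_{p\in Y}\big(|x_p-x_Y|+r_p\big),\qquad R_Y:=\min_{q\in Z\setminus Y}\big(|x_q-x_Y|+r_q\big).
\]
Call $Y$ a \emph{cluster} if $R_Y\ge\Lambda^3r_Y$. In particular $Z$ is a cluster, with $R_Z=\infty$. For $\sqrt\Lambda\le s\le100\Lambda$, define the \emph{neck} of a cluster and the complement of all the necks by
\[
A_Y(s):=\{sr_Y<|z-x_Y|<R_Y/s\},\qquad T(s):=\C\setminus\bigcup_{Y\text{ a cluster}}A_Y(s).
\]

\begin{lemma}\label{Lemma:Necks}
\begin{enumerate}[$(i)$]
\item The annuli $A_Y(\sqrt\Lambda)$ are disjoint, and on them $\sigma(z)=(1+O(\Lambda^{-1/2}))|z-x_Y|$.
\item No node of $Z$ is active at $(z,r)$ if $22r<\sigma(z)$, or if $z\in A_Y(\sqrt\Lambda)$ and $r\le\sqrt\Lambda\,\sigma(z)/100$.
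\item $\int_{T(100\Lambda)}\sigma^{-2}\le C|Z|$.
\end{enumerate}
\end{lemma}
\noindent By $(i)$, each component of $T(s)$ is a closed disk with finitely many disjoint open disks removed. We call these components \emph{zones}.
\begin{proof}
Let $z\in A_Y(\sqrt\Lambda)$. The quantity $|z-x_p|+r_p$ is within $r_Y$ of $|z-x_Y|$ for $p\in Y$, and it is at least $(\sqrt\Lambda-1)|z-x_Y|$ for $p\in Z\setminus Y$. This gives the formula for $\sigma$. It also shows that $z$ determines $Y$, which proves $(i)$.

A node active at $(z,r)$ has $|z-x_p|+r_p\le22r$, which settles the first case of $(ii)$. In the second case, an active node of $Z$ would have to belong to $Y$. But then $|z-x_Y|\le10r_p+|x_p-x_Y|\le10r_Y$, which is false.

For $(iii)$, let $z\in T(100\Lambda)$ and $Y=\{p\in Z:|z-x_p|+r_p\le\Lambda^3\sigma(z)\}$. If $r_Y\le\Lambda^{-2}\sigma(z)$, then $Y$ would be a cluster with $z\in A_Y(100\Lambda)$. So some $p\in Y$ has $r_p\asymp\sigma(z)$ or $|x_p-x_Y|\asymp\sigma(z)$.

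In the second case, use fixed nested nets of the finite set of centers of $Z$. Let $s(x)$ be the largest scale at which a center $x$ belongs to these nets. At scale about $|x_p-x_Y|/10$, the net points nearest to $x_p$ and $x_Y$ are distinct. They cannot both belong to a net of scale larger than $2|x_p-x_Y|$. So one of them has $s(x)\asymp\sigma(z)$.

Thus $z$ lies in one of the disks $B(x_p,Cr_p)$ or $B(x,Cs(x))$, of which there are at most $2|Z|$, and $\sigma(z)$ is comparable to the radius of this disk. This proves $(iii)$.
\end{proof}

\subsection{Strands}
Let $\tilde\sigma\le\sigma$ be a regularization of $\sigma$. For $0<t\le1$, let $u_t$ and $\rho_t$ be given by \eqref{Eq:Height} with $\tau=t\kappa\tilde\sigma$. For small $\kappa$ and large $\Lambda$, Lemma \ref{Lemma:Necks}$(ii)$ shows that every $u_t$ is defined on
\[
U:=\{d<10^3\kappa\sigma\}\cup\bigcup_YA_Y(\Lambda/10).
\]
Moreover, $u_t$ does not depend on $t$ where $d\ge2\kappa\sigma$. Put $M_t=\{z\in U:u_t(z)=0\}$. Until \S\ref{Sec:Tour} we work only with the coarse function $u:=u_1$ and its zero set $M:=M_1$.

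\begin{lemma}[``Local pictures'']\label{Lemma:Pictures}
Let $X\subset X'$ and $s$ be given in one of the following ways.
\begin{enumerate}[$(a)$]
\item $d(z)\le10^3\kappa\sigma(z)$, $s=\sigma(z)$, and $X=X'=B(z,10^4\kappa s)$.
\item $z\in A_Y(\Lambda/10)$, $s=|z-x_Y|$, $X=\{s/10\le|w-x_Y|\le10s\}$, and $X'=B(x_Y,10s)$.
\end{enumerate}
Then there is a line $L$, with signed distance $\ell$, such that $E\cap X'$ lies within $C\eps s$ of $L$ and $|D^j(u-\ell)|\le C\eps s^{1-j}$ on $X$ for $j\le2$. In case $(b)$ we may take $L\ni x_Y$. The constant $C$ does not depend on $\eps$.
\end{lemma}
\begin{proof}
Let $r^*$ be a fixed multiple of $\diam X$ that exceeds $\diam X'$ and $\sup_X\rho_1$. Consider the points $(w,r)$ with $w\in X$ and $\rho_1(w)\le r\le r^*$. They form a connected set. For small $\kappa$ and large $\Lambda$, no bad node is active on it, by Lemma \ref{Lemma:Necks}$(ii)$. Since $\rho_1\ge c\kappa s$ on $X$, boundedly many nodes are active on it, and any two are joined by a chain of neighbors. So all their lines are within $C\eps s$ of each other on $X'$, and make angles at most $C\eps$.

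Take for $L$ the line of a node active at height $r^*$, and apply \eqref{Ineq:Height}. In case $(b)$ translate $L$ through $x_Y$, which is a point of $E\cap X'$.
\end{proof}

We fix $\eps$ so small that these errors are negligible compared with $\kappa s$. Then $M$ is nearly straight at scale $\kappa\sigma$, and every $y\in E$ is within $C\eps\sigma(y)$ of it. Each neck $A_Y(\Lambda/10)$ meets $M$ in exactly two nearly radial, nearly opposite arcs. We call them the \emph{strands of the neck}.

\subsection{A planar graph}
We will change $M$ only in the zones, and only away from $E$. Put
\[
F_0:=\{z\in T(\Lambda):d\ge100\kappa\sigma\}\ \subset\ F:=\{z\in T(20\Lambda):d\ge10\kappa\sigma\}.
\]
Note that $U$ contains the closure of $\C\setminus F_0$. Choose a maximal set of points $c_j\in F$ with $|c_i-c_j|\ge\frac\kappa4\min(\sigma(c_i),\sigma(c_j))$. About each $c_j$ draw a circle with radius between $0.9\kappa\sigma(c_j)$ and $\kappa\sigma(c_j)$. The open disks bounded by these circles cover $F$ and lie in $\{z\in T(21\Lambda):d\ge8\kappa\sigma\}$. No disk contains another, so two circles cross whenever their disks meet.

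We choose the radii one at a time, in uniform general position. Near $c_j$ there are boundedly many earlier circles and earlier crossing points. If the doubled disk meets the closure of $M\setminus F_0$, there is also one nearly straight arc of $M$ to take into account. We keep the radius at distance $c\sigma(c_j)$ from the critical values of $|z-c_j|$ on these circles and this arc, and from the distances between $c_j$ and these crossing points. This excludes boundedly many short intervals, so it is possible for a small absolute $c$. Afterwards all these crossings have angles at least $c'$ and are $c'\sigma$-separated, and arcs that do not cross stay $c'\sigma$ apart.

Cut $M$ at the circles and delete every piece that meets $F_0$. Let $M'$ be the closure of what remains. A deleted piece lies in one disk, and hence in
\begin{equation}\label{Eq:Deleted}
\{z\in T(2\Lambda):d\ge90\kappa\sigma\},
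\end{equation}
which is contained in the interior of $F$. The set $M'$ is a one-manifold with finitely many components. Its endpoints, which we call \emph{loose ends}, lie on circles and belong to \eqref{Eq:Deleted}. One of the local pictures applies at each point of $M'$.

Let $G$ be the union of $M'$ and all the circles. It is a finite planar graph, whose only unbounded edges lie on the two strands of the outermost neck. The vertices of odd degree are exactly the loose ends.

\begin{lemma}[``Pairing'']\label{Lemma:Pairing}
The loose ends can be paired so that each pair is joined by a path along the circles. For each cluster $Y$, the two arcs of $M\cap A_Y(5\Lambda)$ lie in the same component of $G$.
\end{lemma}
\begin{proof}
Fix a zone $T$ of $T(5\Lambda)$. Each boundary circle of $T$ meets $M'$ in exactly two points, its \emph{ports}. The arcs of $M'\cap T$ end at ports or at loose ends. Link the two ports of each boundary circle to each other. The arcs then form closed chains, and open chains that run from one loose end to another. We pair the two ends of each open chain.

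Walk along an open chain, accompanied by a shadow at distance $100\kappa\sigma$ on the left normal. By the local pictures, $E$ is close to the tangent line of the walker, so the shadow stays in $F$. Suppose the walker leaves $T$ at one port and returns at the linked port. By picture $(b)$, both ports and the nearby part of $E$ are close to a single line through the center of that circle. Near both ports the walker moves in the same direction along this line. So the shadow can follow the half circle on the left of the line, staying in $F$, and it arrives on the walker's left. At a loose end, the normal segment to the shadow lies in $F$, by \eqref{Eq:Deleted} and the local picture.

Thus the two ends of the chain are joined by a path in $F$. The circles of the disks that meet this path form a connected set, which meets the circles through the two ends. This proves the first claim.

We prove the second claim by induction, starting with the innermost necks. Let $T$ be the zone just inside $A_Y(5\Lambda)$. Take the chain through its outer ports and remove the link between them. What remains either joins these two ports, or joins them to two paired loose ends. Any link that it uses belongs to an inner neck, whose ports are joined in $G$ by the induction hypothesis.
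\end{proof}

The next lemma is the only place where we use the network $K$.

\begin{lemma}[``Connectivity'']\label{Lemma:Connected}
All of $M'$ lies in one component of $G$.
\end{lemma}
\begin{proof}
We label points by components of $G$. A point of $M'$ gets its own component. A point of $F$ gets the component containing the circle of any disk that covers it. The two rules agree on $M'\cap F$: following $M'$ from a point inside a disk, we reach either the circle of that disk or a loose end on a circle that crosses it. Since $M\setminus M'$ lies in the interior of $F$, the label is defined and locally constant on $M$, and also on $F$.

The plane is covered by the following open sets, each carrying a locally constant label.
\begin{itemize}
\item On $O_1=\{d<200\kappa\sigma\}$, give $z$ the label of the single arc $M\cap B(z,500\kappa\sigma(z))$.
\item On $O_2=\bigcup_YA_Y(\Lambda)$, use the label of the two strands of the neck. These agree by Lemma \ref{Lemma:Pairing}. Give $\infty$ the label of the outermost neck.
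\item On $O_3=\{d>100\kappa\sigma\}\cap\operatorname{int}T(2\Lambda)$, use the label from $F$.
\end{itemize}
The first two labels agree on $O_1\cap O_2$. We show that the third agrees with them at each $z\in K\cap O_3\cap(O_1\cup O_2)$.

By Lemma \ref{Lemma:Necks}$(ii)$, no node of $Z$ is active at $(z,d(z))$. So $z$ is not in a costly square, and $\beta_E(z,4d(z))\le10^{-3}$. Rescale so that $d(z)=1$, and let $x\in E$ be nearest to $z$. Let $L$ be the line of picture $(a)$ if $z\in O_1$, and of picture $(b)$ otherwise. Then $E\cap B(z,4)$ is within $C\eps$ of $L$.

Suppose some $y\in E$ has $1/2\le|y-x|\le3/2$. Then $L$ and a line through $z$ both pass within $1/200$ of $x$ and of $y$. So $z$ is within $1/4$ of $L$, and a segment of length less than $1/2$ joins $z$ to $M$. If there is no such $y$, then $d\ge1/2$ on the unit circle about $x$. This circle passes through $z$, and it meets $M$ because $u$ changes sign on it.

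In both cases a path in $B(z,2)\cap\{d\ge1/2\}$ joins $z$ to $M$. If $z\in O_1$, the path stays in $B(z,400\kappa\sigma(z))$. If $z\in A_Y(\Lambda)$, the distance to $x_Y$ changes by a factor of at most $8$ along it, because $x_Y\in E$. Either way the path stays in the local picture and in $F$, and it ends on an arc of $M$ that defines the first or second label. This proves the agreement.

The label is therefore locally constant on the connected set $K$, and hence constant. Now $K$ contains $E$, and it crosses every neck because it contains $x_Y$ and $\infty$. A point of $M'$ lies either on a strand of a neck or in $\{d\le100\kappa\sigma\}$. In the latter case it has the same label as a nearest point of $E$. So all points of $M'$ have the same label.
\end{proof}

\subsection{The tour}\label{Sec:Tour}

\begin{proof}[Proof of the upper bound in Theorem \ref{Thm:Main}]
By Proposition \ref{Prop:Flat} we may assume that some node is bad, and use the construction above.

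\emph{Step 1: a coarse curve.} Discard the components of $G$ that miss $M'$. Join each pair of loose ends by a path along the circles, and double the edges that are used an odd number of times. With a vertex added at $\infty$, we obtain a connected planar graph in which every degree is even and at most $8$.

At each vertex, pair up the edges without crossings. This produces disjoint closed curves. If there are several, then by connectivity two of them use adjacent edges at some vertex, and we merge them by a band between these edges. Repeating this, we arrive at one Jordan curve through $\infty$ that contains every edge.

By general position and the local pictures, the doubled edges and the new connections can be drawn in a $c\sigma$-neighborhood of the circles with uniform bounds. Indeed, only finitely many pairings can occur at a vertex. We get a smooth curve $\Gamma_1$ with curvature $O(1/\sigma)$ and an embedded tubular neighborhood of width $c\sigma$. It coincides with $M$ outside
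\[
W:=\{z\in T(25\Lambda):d\ge6\kappa\sigma\}.
\]

\emph{Step 2: refining toward $E$.} The vector field $-\partial_tu_t\,\nabla u_t/|\nabla u_t|^2$ does not depend on the sign of $u_t$. It is smooth, vanishes where $d\ge2\kappa\sigma$, and is $O(\sigma)$. So it generates diffeomorphisms $\Phi_t$ of $\C$, $0<t\le1$, with $\Phi_1=\mathrm{id}$ and $\Phi_t(M)=M_t$. They fix $\{d\ge2\kappa\sigma\}$ pointwise. Thus $\Gamma_t:=\Phi_t(\Gamma_1)$ is a smooth curve that coincides with $M_t$ outside $W$.

At $y\in E$ we have $|u_t(y)|\le C\eps t\kappa\sigma(y)$. Following the gradient gives
\begin{equation}\label{Ineq:Close}
\dist(y,\Gamma_t)\le C\eps t\kappa\sigma(y)\quad(y\in E),\qquad\text{and so}\qquad\dist(z,\Gamma_t)\le C\rho_t(z)\quad(z\in\C).
\end{equation}

\emph{Step 3: the energy.} Let $W'=\{z\in T(100\Lambda):d\ge3\kappa\sigma\}$. Take a cutoff $0\le\chi\le1$ supported in $W'$, equal to $1$ on a $c\sigma$-neighborhood of $W$, with $|D^j\chi|\le C\sigma^{-j}$. Let $\varsigma=\pm1$ indicate the two sides of $\Gamma_t$.

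Near $W'$ we have $\Gamma_t=\Gamma_1$. Smoothly truncating the signed distance to this curve at height $c\tilde\sigma$ gives a function $g$ on $W'$ with sign $\varsigma$ and
\[
|g|\asymp\min\big(\dist(\cdot,\Gamma_t),\sigma\big),\qquad|D^jg|\le C\sigma^{1-j}\quad(j\le2).
\]
Outside $W$, both $u_t$ and $\varsigma$ change sign exactly across $\Gamma_t$. So $\varsigma|u_t|$ is locally $\pm u_t$ there, and
\[
v_t:=\chi g+(1-\chi)\,\varsigma|u_t|
\]
is a smooth function on $\C$ that vanishes on $\Gamma_t$.

We claim that $|v_t|\ge c\dist(\cdot,\Gamma_t)$. The two terms have the same sign, so it is enough to check $g$ and $u_t$ separately. For $g$ the bound follows from \eqref{Ineq:Close}, since $\rho_t\le C\sigma$. For $u_t$, at a point where $\chi<1$, it follows from \eqref{Ineq:Close} if $|u_t|\ge c\rho_t$. Otherwise, for $c$ small, the gradient line reaches a zero of $u_t$ outside $W$ within distance $2|u_t|$, and this zero lies on $\Gamma_t$.

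On $W'$ we have $\rho_t\asymp\sigma$, and so $|D^2v_t|\le C/\sigma$. Off $W'$ we have $v_t=\pm u_t$ locally. By \eqref{Ineq:Hessian}, Lemma \ref{Lemma:Necks}$(iii)$ and \eqref{Ineq:Z},
\[
\int_\C|D^2v_t|^2\le C(\cB+\cT)+C\int_{W'}\sigma^{-2}\le C(\cB+\cT+\cS).
\]
Lemma \ref{Lemma:Defining} and Proposition \ref{Prop:Upper} now give $I(\Gamma_t)\le C(\cB+\cT+\cS)$, uniformly in $t$. Letting $t\to0$ and using \eqref{Ineq:Close} and \eqref{Ineq:LSC} proves the upper bound.

The last sentence of the theorem follows from Proposition \ref{Prop:Flat} and the lower bound.
\end{proof}

\section{Corollaries and examples}\label{Sec:Cor}

\begin{proof}[Proof of Corollary \ref{Cor:Connected}]
Taking $K=E\cup\{\infty\}$ gives $\cS(E)=0$. Every node is thick, so $\cT(E)\le C\cB(E)$ by \eqref{Ineq:Angle}. Finally, $m(\Gamma)=I(\Gamma)$ for a curve $\Gamma$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor:Subsets}]
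Condition $(i)$ is necessary by Theorem \ref{Thm:Main}. Condition $(ii)$ is necessary because a proper closed subset of a Jordan curve does not separate the sphere.

Conversely, assume $(i)$ and $(ii)$. By Corollary \ref{Cor:Connected} and Proposition \ref{Prop:Flat}, we may suppose that $\C\setminus E$ is connected and that some node is bad. It suffices to show $\cS(E)<\infty$. Let $Z$ be the set of bad nodes alone, and construct $u_t$, $M'$ and $\Phi_t$ as in \S\ref{Sec:General}. None of these requires a network $K$.

Pass to a sequence $t\to0$ along which, for each of the finitely many components $J$ of $M'$, the closure of $\Phi_t(J)$ in $\hat\C$ converges to a continuum $J_0$. The union $K_0$ of these continua contains $E\cup\{\infty\}$. Near a finite point $z\in K_0\setminus E$ we have $u_t=H(\cdot,\tilde d)$ for small $t$, so $H(z,\tilde d(z))=0$. By \eqref{Ineq:Height}, $\beta_E(z,4d(z))\le C\eps_p$ for a node $p$ active at $(z,\tilde d(z))$. By Lemma \ref{Lemma:Lines}, the sum in the definition of $\cS(E)$ is finite for $K_0$.

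Each $J_0$ meets $\C\setminus E$. This is clear if $J$ has a loose end, since loose ends are fixed by $\Phi_t$. Otherwise $J$ separates the plane. Take two points at distance $10\kappa\sigma$ from $J$, on opposite sides of it along a normal. They lie off $E$ and are fixed by $\Phi_t$, so every $\Phi_t(J)$ separates them. A path joining them in $\C\setminus E$ therefore meets $J_0$.

We can thus make $K_0$ connected by adding finitely many compact paths in $\C\setminus E$. These meet finitely many Whitney squares, and so $\cS(E)<\infty$.
\end{proof}

Corollary \ref{Cor:Connected} shows that the bending cost is needed in Theorem \ref{Thm:Main}: a smooth curve with one corner added has $\cS=0$ and $\cB=\infty$, while $\cT<\infty$ if each $y$ is chosen on the same arm as $x_p$ and the corner is a point of every net. We finish with examples for the other two costs.

\begin{example}[Steiner cost]\label{Eg:OnePoint}
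Let $E_\theta=[0,\infty)\cup\{e^{2i\theta}\}$ with $0<\theta\le\pi/2$, so that $m(E_\theta)=-8\log\sin\theta$ by \eqref{Eq:OnePoint}. Let $a=\sin2\theta$ be the distance from the isolated point to $\R$, and let $b$ be its distance to the ray. Only nodes whose disks meet both the point and the ray produce any bending or twisting. There are boundedly many of these at each scale $r\ge cb$, and none at smaller scales. Their $\beta$-numbers, and the angles of their lines with $\R$, are $O(a/r)$. Hence $\cB+\cT\le C(a/b)^2$.

As $\theta\to\pi/2$ we are in the flat case, and $\cB+\cT\asymp m(E_\theta)\asymp(\pi/2-\theta)^2$. As $\theta\to0$ the sum $\cB+\cT$ stays bounded, and so Theorem \ref{Thm:Main} gives $\cS(E_\theta)\asymp\log(1/\theta)$. This is the number of Whitney squares that a path must cross to get from the isolated point to the free end of the ray.
\end{example}

\begin{example}[Twisting cost]\label{Eg:Twist}
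Let $E=\{0\}\cup\{z_j:j\ge1\}$ with $z_j=i^j2^{-j^2}$, and choose nets that all contain $0$. At each scale $r$, only the boundedly many nodes within $Cr$ of $0$ can have nonzero $\beta$. If $z_j$ is the largest point with $|z_j|\le Cr$, these $\beta$-numbers are $O(|z_{j+1}|/r)$. Therefore
\[
\cB(E)\le C\sum_j|z_{j+1}/z_j|^2<\infty .
\]
On the other hand, the line at $0$ turns by $\pi/2$ between the levels $j^2+2$ and $(j+1)^2$ for each $j\ge2$. So $\cT(E)\ge c\sum1/j=\infty$, and $m(E)=\infty$. This convergent sequence satisfies Bishop's $\beta^2$ condition, yet it lies on no Weil--Petersson curve through $\infty$.
\end{example}

\end{document}
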